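# Key Superposition Achieves Collusion-Resistant Retrieval and Secure Computation with Quasi-Polynomial Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies how much communication is needed for unconditional privacy against large coalitions, in two settings:

(a) Private Information Retrieval (PIR), where a client reads one bit of an $N=2^n$ bit database held by $K$ servers; and

(b) secure multiparty computation, where $K$ parties evaluate an arbitrary function of $n$ input bits.

When a constant fraction of many participants may collude, the known solutions to both problems are exponential in $n$. We show that quasi-polynomial communication suffices. The construction uses masked products, which resemble the superposition of security keys and privacy keys in cache-aided function retrieval, with the queries of earlier servers in the role of the library. It combines these with the recent two-server degree reduction of Ball, Podolskii and Prior. The resulting PIR schemes are perfectly private against $K-1$ servers with $2^{O(K\log^2 n)}$ bits, and against $(1-\varepsilon)K$ servers with $K\cdot 2^{O(\varepsilon^{-1}\log^3 n)}$ bits. Consequently, every function can be computed securely at the optimal threshold $t<K/2$ with $\mathrm{poly}(K)\cdot 2^{O(\log^3 n)}$ bits.

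## I. Introduction

An honest majority of $K$ parties can compute any function with information-theoretic security [1]–[3]. The classical protocols communicate for every gate of a circuit, and most functions of $n$ bits need about $2^n/n$ gates. Without security, $n$ bits suffice to make the input known. Whether security at the optimal threshold really requires exponential communication has been open since the work of Beaver, Feigenbaum, Kilian and Rogaway [4]. The question is closely tied to PIR with colluding servers [5].

**PIR with colluding servers** was already considered in [6]. A scheme is $t$-private if no $t$ servers together learn anything about the requested index. Woodruff and Yekhanin [7] achieve communication $\mathrm{poly}(K)\,N^{1/\lfloor(2K-1)/t\rfloor}$, which is $N^{\Omega(1)}$ whenever $t/K$ is bounded below. Dvir and Gopi [8] achieve $N^{o(1)}$ for $t=1$. The transformation of Barkol, Ishai and Weinreb [9] extends this to fixed $t$, with a number of servers exponential in $t$.

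**Secure computation of arbitrary functions** is possible with polynomial communication when $t=O(K\log n/n)$ [4]. Beimel, Ishai, Kumaresan and Kushilevitz [10] used PIR to obtain subexponential communication for three parties. To our knowledge, no bound of the form $2^{o(n)}$ was known for $n$ parties with one bit each, of whom a constant fraction collude.

The closest earlier work is by Ball, Podolskii and Prior [11]. They give two-server PIR and private simultaneous messages protocols with $2^{O(\log^2 n)}$ bits. Their method lowers the degree of a polynomial in one server's variables by means of masked products. Their PIR scheme is private against a single server.

A related construction is the key superposition of Yan and Tuninetti [12]. In their caching system, a user stores the sum of a *security key*, which is a one-time pad, and a term that is bilinear in a random *privacy key* and the library. The pad protects the library. The independent privacy keys protect the demands against every colluding set of users. The masked products of [11] have the same form. We use this form to add servers one at a time, taking as the library of each new server everything that the earlier servers hold.

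### A. Paper Contributions

1. We construct a $(K-1)$-private $K$-server PIR scheme with communication $2^{O(K\log^2 n)}$. The main step is a transfer lemma for superposition keys. Adding a server increases the degree of all answers by only $3n$, and multiplies the query length by a factor that does not depend on its current value. The lemma can therefore be applied repeatedly.

2. We obtain privacy against any constant fraction of the servers, for every $K$, with communication $K\cdot2^{O(\log^3 n)}$.

3. We show that every function has a secure protocol with an honest majority and quasi-polynomial communication. Security is perfect against passive corruptions and, given broadcast, statistical against active ones.

The algebraic tools in Lemmas 1 and 2 and the degree-reduction step are due to [11]. We prove the versions needed here in full. The new ingredients are the transfer lemma, which controls the degree on both sides, and the chain of servers built from it.

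### B. Paper Organization

Section II gives the model. Section III defines superposition layers and works through an example. Section IV states the results, which are proved in Sections V–VII. Section VIII concludes. Two lemmas are proved in the Appendix.

### C. Notations

We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$. Throughout, $n\ge2$ and the constants in $O(\cdot)$ are absolute. For $u\in\{0,1\}^n$ and $S\subseteq[n]$, let $u_S=\prod_{a\in S}u_a$, with $u_\emptyset=1$. The Hamming weight of $u$ is $|u|$. The degree of a function on a Boolean cube is the degree of its multilinear polynomial.

For a prime $q$, let $w=\lceil\log q\rceil$. An element of $\mathbb F_q$ is stored as the $w$ binary *digits* of its representative in $\{0,\dots,q-1\}$. It is a linear function over $\mathbb F_q$ of these digits.

## II. System Model

Each of $K$ servers stores the database $f:\{0,1\}^n\to\{0,1\}$. A client wants $f(x)$.

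*Query Phase.* The client draws $\rho$ uniformly from a product of copies of $\mathbb F_2$ and $\mathbb F_q$. It sends $Z_k=Z_k(x,\rho)$ to server $k$.

*Answer Phase.* Server $k$ returns $A_k=A_k(f,Z_k)$. The client computes an output from $x$, $\rho$ and the answers.

A $t$-private scheme must satisfy two conditions.

- **[Correctness]** The output equals $f(x)$ for all $f$, $x$ and $\rho$.
- **[Privacy]** For every $\mathcal C\subseteq[K]$ with $|\mathcal C|\le t$, the distribution of $(Z_k)_{k\in\mathcal C}$ does not depend on $x$.

*Objective.* We minimize the *communication*, which is the total length of the queries and answers. We also track the *client size*, which is the size of Boolean circuits that compute the queries and the output. These circuits do not depend on $f$.

In *secure computation*, $f$ is public and the bits of $x$ are divided arbitrarily among $K$ parties joined by private channels. All parties should learn $f(x)$. Perfect passive security means that the view of any $t$ parties can be sampled exactly from their inputs and $f(x)$. Active security has the usual real-versus-ideal meaning, with guaranteed output [13]. Local computation is not restricted in either problem.

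**Remark 1 (Direct recursion).** The two-server scheme of [11] can be applied to itself, by treating each query as the index of a new retrieval problem. A tree of depth $\lceil\log K\rceil$ then gives privacy against $K-1$ servers. Each level squares the logarithm of the query length, so the resulting bound is $2^{(\log n)^{O(K)}}$. This is worse than downloading the database once $K$ is of order $\log n$, which is the size needed in Section VI. Table I compares the schemes.

**Table I.** PIR with $K$ servers and $N=2^n$ bits.

| Scheme | Colluding servers | Communication |
|---|---|---|
| [4], [6] | $O(K\log n/n)$ | $\mathrm{poly}(K,n)$ |
| [7] | $t<K$ | $\mathrm{poly}(K)\,2^{n/\lfloor(2K-1)/t\rfloor}$ |
| [8] with [9] | fixed $t$, $K=2^t$ | $2^{o(n)}$ |
| [11] | $1$ | $2^{O(\log^2n)}$ |
| [11] with Remark 1 | $K-1$ | $2^{(\log n)^{O(K)}}$ |
| Theorem 1 | $K-1$ | $2^{O(K\log^2n)}$ |
| Theorem 2 | $(1-\varepsilon)K$ | $K\cdot2^{O(\varepsilon^{-1}\log^3n)}$ |

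## III. Superposition Layers and a Toy Example

### A. Superposition Layers

The client builds each query as a growing list of bits. The servers never communicate with one another.

**Definition 1 (Layer).** Consider two servers. The *holder* has a list $Z$. The *newcomer* has a list $Y$ that contains its privacy key $u\in\{0,1\}^n$. In one *layer*, the client does the following for every $a\in[n]$ and every entry $\gamma$ that is in $Z$ when the layer starts. It draws a fresh uniform security key $V_{a,\gamma}\in\mathbb F_q$ and forms the superposition key

$$U_{a,\gamma}=V_{a,\gamma}+u_a\gamma. \tag{1}$$

It appends the digits of $V_{a,\gamma}$ to $Z$ and the digits of $U_{a,\gamma}$ to $Y$.

A layer multiplies the length of $Z$ by $1+nw$. It adds the same number of bits to both lists.

### B. A Toy Example

Let server 1 hold one bit $\gamma$, and let server 2 have the privacy key $(u_1,u_2,u_3)$. After one layer, server 1 has $V_1,V_2,V_3$ and server 2 has $U_a=V_a+u_a\gamma$ for $a\in[3]$. Server 2 can compute

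$$G=u_1U_2U_3+u_2U_1U_3+u_3U_1U_2-2U_1U_2U_3 .$$

Expanding and using $\gamma^2=\gamma$ gives

$$\gamma u_1u_2u_3=G+2V_1V_2V_3-(1-2\gamma)(u_1V_2V_3+u_2V_1V_3+u_3V_1V_2).$$

Apart from $G$, the right side has degree one in $u$, and server 1 can compute its coefficients. The client knows $u$, so it can finish the evaluation.

Both $G$ and these coefficients are polynomials of low degree in the bits of a single server. Hence the two lists can serve as libraries when a third server joins.

Privacy survives this addition. Each pair $(V,U)$ is shared by two servers. A coalition that contains only one of them sees a uniform symbol. A coalition that contains both already knew the product $u_a\gamma$.

## IV. Main Results

### A. Privacy Against All but One Server

**Theorem 1.** *For every $K\ge2$ there is a $(K-1)$-private $K$-server PIR scheme with communication and client size $2^{O(K\log^2 n)}$.*

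For fixed $K$ the communication is $(\log N)^{O(\log\log N)}$, the same form as the two-server bound of [11]. It is $N^{o(1)}$ for all $K=o(n/\log^2n)$.

### B. Privacy Against a Constant Fraction

**Theorem 2.** *For every $K\geq 1$ and $\varepsilon\in(0,1)$ there is a $K$-server PIR scheme that is private against every set of at most $(1-\varepsilon)K$ servers. Its communication is $K\cdot2^{O(\varepsilon^{-1}\log^3n)}$ and its client size is $\mathrm{poly}(K)\cdot2^{O(\varepsilon^{-1}\log^3n)}$.*

### C. Secure Computation of Arbitrary Functions

**Theorem 3.** *Every $f:\{0,1\}^n\to\{0,1\}$ can be computed by $K$ parties in each of the following ways.*

1. *With perfect passive security for $t<K/2$, using $\mathrm{poly}(K)\cdot2^{O(\log^3n)}$ bits.*
2. *Given broadcast, with active security and error $2^{-\lambda}$ for $t<K/2$, using $\mathrm{poly}(K,\lambda)\cdot2^{O(\log^3n)}$ bits.*
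3. *Given ideal oblivious transfer, with perfect passive security. The number of bits and transfers is $\mathrm{poly}(K)\cdot2^{O(\varepsilon^{-1}\log^3n)}$ for $t\le(1-\varepsilon)K$, and $2^{O(K\log^2n)}$ for $t=K-1$.*

**Remark 2 (Optimal threshold).** With private channels alone, some functions cannot be computed securely for $t\ge K/2$, however much is communicated [1]. Thus part 1 has the best possible threshold.

## V. PIR Schemes Based on Key Superposition (Proof of Theorem 1)

If $K>n$, one server sends the whole database, and $2^n\le2^K$. So assume $K\le n$, and set

$$D=3n^2,\qquad s_0=8\lceil\log(D+1)\rceil,\qquad R=\lfloor64\ln n\rfloor+1,\qquad \mathcal S=\{S\subseteq[n]:|S|<s_0\}.$$

### A. Preliminary Lemmas

The first two lemmas are variants of Lemmas 7 and 5 of [11]. The second adapts a construction of Sherstov [14]. Both are proved in the Appendix.

**Lemma 1 (Flat extension).** *Over any field, and for all $j,d\ge0$, there is a polynomial $\Phi$ in $j$ variables of degree at most $j+2d$ with the following property. For every $\gamma\in\{0,1\}^j$, all monomials of $\Phi(\gamma+B)-\gamma_1\cdots\gamma_j$, as a polynomial in $B$, have degree greater than $d$.*

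**Lemma 2 (Degree drop).** *There is a prime $q\le2^{O(n)}$ with the following property. Let $s_0\le s\le n$ and $d=\lfloor s/64\rfloor$. Then there are a linear form $z(u)=\sum_{a=1}^s\theta_au_a$ and a function $\mu:\{0,1\}^s\to\mathbb F_q$ such that*

1. *the coefficient of $u_1\cdots u_s$ in $\mu z^D$ is $1$;*
2. *$\mu z^e$ has degree at most $s-d-1$ for $0\le e\le D-d-1$.*

Fix this $q$, so that $w=O(n)$.

**Lemma 3 (Transfer).** *Let $m+2n\le D$. Let a holder with list $Z^{(0)}$ and a newcomer with list $Y^{(0)}=u$ go through $R$ layers, and let $Z^{(r)},Y^{(r)}$ be the lists after layer $r$.*

*For every polynomial $P(u,Z^{(0)})$ over $\mathbb F_q$ of degree at most $m$ in $Z^{(0)}$, there are polynomials $G$ and $(H_S)_{S\in\mathcal S}$ such that*

$$P(u,Z^{(0)})=G(Y^{(R)})+\sum_{S\in\mathcal S}u_S\,H_S(Z^{(R)}) \tag{2}$$

*for all values of $u$, $Z^{(0)}$ and the security keys. Moreover, $\deg G\le m+3n$ and $\deg H_S\le m+2n$.*

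*Proof.* Regard all expressions as functions of $u$, $Z^{(0)}$ and the security keys. Put

$$\sigma_r=n(63/64)^r,\qquad m_r=m+\tfrac1{32}(\sigma_0+\dots+\sigma_{r-1})\le m+2n .$$

Let $\mathcal G$ be the space of polynomials of degree at most $m+3n$ in $Y^{(R)}$. Let $\mathcal P_r$ be spanned by the terms

$$u_S\,\gamma_1\cdots\gamma_j,$$

where $\gamma_1,\dots,\gamma_j$ are distinct entries of $Z^{(r)}$, $j\le m_r$, and either $S\in\mathcal S$ or $|S|\le\sigma_r$.

We have $P\in\mathcal P_0$. Since $\sigma_R<1$, only sets in $\mathcal S$ occur in $\mathcal P_R$. It therefore suffices to prove that

$$\mathcal P_{r-1}\subseteq\mathcal G+\mathcal P_r\qquad\text{for all } r\in[R].$$

Take a spanning term $u_S\gamma_1\cdots\gamma_j$ of $\mathcal P_{r-1}$, and use induction on $s=|S|$. If $S\in\mathcal S$, the term already lies in $\mathcal P_r$.

Otherwise $s_0\le s\le\sigma_{r-1}$. Take $d,z,\mu$ from Lemma 2, applied to the variables $(u_a)_{a\in S}$, and take $\Phi$ from Lemma 1. Then

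$$\deg\Phi\le j+2d\le m_r\le D .$$

Using the keys of layer $r$, define for $i\in[j]$

$$y_i=\sum_{a\in S}\theta_aU_{a,\gamma_i},\qquad B_i=\sum_{a\in S}\theta_aV_{a,\gamma_i}.$$

By (1), $y_i=z\gamma_i+B_i$.

Let $\Phi^*(z,y)=z^D\Phi(y/z)$, which is a polynomial because $\deg\Phi\le D$. Expand $\Phi(\gamma+B)=\sum_l\Psi_l(\gamma,B)$, where $\Psi_l$ is homogeneous of degree $l$ in $B$ and has total degree at most $j+2d$. As formal polynomials,

$$\Phi^*(z,z\gamma+B)=\sum_lz^{D-l}\Psi_l(\gamma,B).$$

For Boolean $\gamma$, Lemma 1 gives $\Psi_0=\gamma_1\cdots\gamma_j$ and $\Psi_1=\dots=\Psi_d=0$. Multiplying by $\mu$ yields

$$\mu z^D\,\gamma_1\cdots\gamma_j=\mu\,\Phi^*(z,y)-\sum_{l=d+1}^{j+2d}\mu z^{D-l}\,\Psi_l(\gamma,B). \tag{3}$$

We examine the three parts of (3).

- The function $\mu\,\Phi^*(z,y)$ has degree at most $n$ in $u$ and at most $j+2d$ in the digits of the superposition keys. It lies in $\mathcal G$.
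- By Lemma 2, each $\mu z^{D-l}$ in the sum has degree at most $s-d-1\le63s/64\le\sigma_r$. Each $\Psi_l(\gamma,B)$ is a polynomial of degree at most $m_r$ in $Z^{(r)}$. So the sum lies in $\mathcal P_r$.
- By Lemma 2, the left side equals $u_S\gamma_1\cdots\gamma_j$ plus a linear combination of terms $u_{S'}\gamma_1\cdots\gamma_j$ with $S'\subsetneq S$. These terms lie in $\mathcal G+\mathcal P_r$ by induction.

Hence $u_S\gamma_1\cdots\gamma_j\in\mathcal G+\mathcal P_r$. ∎

### B. Proof of Theorem 1

*Query Phase.* The client draws independent uniform privacy keys $\mathbf p_2,\dots,\mathbf p_K\in\{0,1\}^n$ and sets

$$\mathbf p_1=x\oplus\mathbf p_2\oplus\dots\oplus\mathbf p_K.$$

It initializes $Z_k=\mathbf p_k$ for all $k$. It then performs rounds $k=2,\dots,K$. In round $k$, for each $i<k$, it runs $R$ layers with server $i$ as the holder and server $k$ as the newcomer, using $u=\mathbf p_k$. Finally, it sends each list $Z_k$ to server $k$.

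*Answer Phase.* For $\mathbf S=(S_2,\dots,S_k)\in\mathcal S^{k-1}$, write $\pi_{\mathbf S}=\prod_{j=2}^k(\mathbf p_j)_{S_j}$. We show below that there are polynomials $F_{i,\mathbf S}$, determined by $f$, such that

$$f(x)=\sum_{i=1}^K\ \sum_{\mathbf S\in\mathcal S^{K-1}}\pi_{\mathbf S}\,F_{i,\mathbf S}(Z_i). \tag{4}$$

Server $i$ returns $A_i=(F_{i,\mathbf S}(Z_i))_{\mathbf S}$, and the client evaluates (4).

*Correctness.* We claim that after round $k$,

$$f(\mathbf p_1\oplus\dots\oplus\mathbf p_K)=\sum_{i=1}^k\ \sum_{\mathbf S\in\mathcal S^{k-1}}\pi_{\mathbf S}\,F^{(k)}_{i,\mathbf S}(Z_i,\mathbf p_{k+1},\dots,\mathbf p_K), \tag{5}$$

where each $F^{(k)}_{i,\mathbf S}$ has degree at most $(3k-2)n$ in $Z_i$. For $k=1$, meaning before round 2, take the multilinear polynomial of the left side.

Suppose (5) holds for some $k<K$. Expand $F^{(k)}_{i,\mathbf S}$ in the monomials of $\mathbf p_{k+2},\dots,\mathbf p_K$. Each coefficient is a polynomial $P(\mathbf p_{k+1},Z_i)$ of degree at most $m=(3k-2)n$ in $Z_i$. Since $m+2n=3kn\le D$, Lemma 3 applies to the layers between servers $i$ and $k+1$.

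In (2), assign $G$ to server $k+1$ with the index $(\mathbf S,\emptyset)$. Assign $H_S$ to server $i$ with the index $(\mathbf S,S)$. All degrees are at most $m+3n=(3(k+1)-2)n$. Collecting terms proves (5) for $k+1$. The case $k=K$ is (4).

*Privacy.* Let the coalition consist of all servers except $h$. Its initial view $(\mathbf p_k)_{k\ne h}$ is uniform for every $x$.

Now consider the pairs $(V,U)$ in the order in which they are created. Such a pair has a holder $i$ and a newcomer $k$, and $U=V+p_{k,a}\gamma$ for an earlier entry $\gamma$ of $Z_i$. The key $V$ is uniform and independent of everything created before it. There are three cases.

- If $h=k$, the coalition receives only $V$, which is uniform given the past.
- If $h=i$, it receives only $U$, which is also uniform given the past.
- Otherwise it receives both. The bits $p_{k,a}$ and $\gamma$ are already in its view, so the conditional law of $(V,U)$ is determined by that view.

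In each case, the law of the new symbols given the view so far does not depend on $x$. By induction, neither does the law of the whole view.

*Performance.* Let $\Lambda_k$ be the total length of $Z_1,\dots,Z_k$ after round $k$, with $\Lambda_1=n$. In round $k$, each holder's list grows by the factor $(1+nw)^R$. The newcomer gains as many bits as all the holders together. Thus

$$\Lambda_k\le n+2(1+nw)^R\Lambda_{k-1}\le3(1+nw)^R\Lambda_{k-1}.$$

Since $(1+nw)^R=2^{O(\log^2n)}$, the queries have $2^{O(K\log^2n)}$ bits.

The answers have $Kw|\mathcal S|^{K-1}$ bits, and $|\mathcal S|\le(n+1)^{s_0}=2^{O(\log^2n)}$. The client spends $\mathrm{poly}(n)$ gates on each symbol sent or received. This proves Theorem 1. ∎

**Remark 3 (Database security).** As in [12], security can be added to privacy. Let the servers share uniform vectors $V_k$ of the same length as $A_k$, and uniform scalars $V_k'$ that sum to zero. The client also sends additive shares $\pi^{(k)}$ of the vector $\pi=(\pi_{\mathbf S})_{\mathbf S}$. Server $k$ returns

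$$A_k+V_k\qquad\text{and}\qquad U'_k=V_k'+\Big\langle\pi^{(k)},\sum_iV_i\Big\rangle .$$

These answers are uniform subject to $\sum_k\langle\pi,A_k+V_k\rangle-\sum_kU_k'=f(x)$. So an honest client learns only $f(x)$. Any $K-1$ shares of $\pi$ are uniform, so privacy is unaffected.

## VI. Privacy Against a Constant Fraction (Proof of Theorem 2)

We start from the polynomial-curve scheme of [4], [6], and replace each of its servers by a small committee, following an idea of Bracha [15]. If $K\ge2^n$, downloading the database suffices. So assume $K<2^n$, and put

$$\tau=K+1,\qquad L=n\tau+1,\qquad c=\lceil\varepsilon^{-1}\ln(4en)\rceil .$$

### A. Preliminary Lemma

A *committee* is a $c$-tuple of servers, with repetitions allowed. A coalition *captures* a committee if it contains all of its members.

**Lemma 4.** *There are $L$ committees such that every coalition of at most $(1-\varepsilon)K$ servers captures fewer than $\tau$ of them.*

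*Proof.* Choose all members independently and uniformly. A fixed coalition captures each committee with probability at most $(1-\varepsilon)^c\le1/(4en)$. Since $L\le2n\tau$, it captures at least $\tau$ committees with probability at most

$$\binom L\tau(4en)^{-\tau}\le\Big(\frac{eL}{4en\tau}\Big)^{\tau}\le2^{-K-1}.$$

There are at most $2^K$ coalitions, so a suitable choice exists. ∎

### B. Proof of Theorem 2

Let $v=\lceil\log(L+1)\rceil$, so that $v=O(n)$. Fix distinct nonzero $\alpha_1,\dots,\alpha_L\in\mathbb F_{2^v}$. Let $\tilde f$ be the multilinear extension of $f$ over this field.

*Scheme.* The client draws uniform $\mathbf r_1,\dots,\mathbf r_\tau\in\mathbb F_{2^v}^n$ and defines

$$\xi(\alpha)=x+\sum_{j=1}^\tau\alpha^j\mathbf r_j .$$

Each of the $v$ bits of $\tilde f$ is a database with an index of $nv$ bits. For each $l\in[L]$, the client retrieves the bits of $\tilde f(\xi(\alpha_l))$ from committee $l$. It uses independent runs of the $c$-server scheme of Theorem 1. A server that occurs several times in a committee plays all of those roles.

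*Correctness.* The polynomial $\tilde f(\xi(\alpha))$ has degree at most $n\tau=L-1$. The client interpolates it and outputs its value at $0$, which is $f(x)$.

*Privacy.* Fix a coalition and condition on the curve $\xi$. The runs are then independent. In a committee that is not captured, the coalition misses at least one role. By Theorem 1, its view of those runs does not depend on the curve.

The law of its whole view therefore depends only on the points $\xi(\alpha_l)$ of the captured committees. There are fewer than $\tau$ such points, so they are jointly uniform for every $x$.

*Performance.* There are $Lv=O(Kn^2)$ runs. Since $nv=O(n^2)$, each costs $2^{O(c\log^2n)}=2^{O(\varepsilon^{-1}\log^3n)}$. Evaluating the curve and interpolating add $\mathrm{poly}(K,n)$ gates to the client. ∎

## VII. Secure Computation (Proof of Theorem 3)

The parties emulate the PIR client jointly, and each of them acts as one server. This route from PIR to secure computation goes back to [4], [5], [10].

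### A. Preliminary Lemma

**Lemma 5 (Known protocols).** *The following hold for Boolean circuits of total size $s$ whose inputs and outputs are assigned to $K$ parties.*

1. *For $t<K/2$, they can be evaluated with perfect passive security using $\mathrm{poly}(K)\,s$ bits [1].*
2. *Given ideal oblivious transfer, the same holds for every $t<K$, with $\mathrm{poly}(K)\,s$ bits and transfers [16].*
3. *Given broadcast and $t<K/2$, the parties can emulate a trusted party that keeps a private state, tosses coins, and evaluates a publicly determined sequence of such circuits. The emulation is actively secure with error $2^{-\lambda}$ and uses $\mathrm{poly}(K,\lambda,s)$ bits [3], [17].*

By sequential composition [13], it suffices to prove security when these evaluations are ideal.

### B. Passive Security

Take a $t$-private PIR scheme. Party $k$ draws $\rho_k$ uniformly from the group in which $\rho$ takes values. Let $\rho=\sum_k\rho_k$. The protocol has three steps.

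1. The parties securely evaluate the query circuit on $(x,\rho)$. Party $k$ receives $Z_k$.
2. Party $k$ computes $A_k(f,Z_k)$ locally.
3. The parties securely evaluate the output circuit on $(x,\rho,A_1,\dots,A_K)$. Everyone receives $f(x)$.

A coalition $\mathcal C$ sees its own inputs, $(\rho_k)_{k\in\mathcal C}$, $(Z_k)_{k\in\mathcal C}$ and $f(x)$. Given $(\rho_k)_{k\in\mathcal C}$, the sum $\rho$ is uniform. By PIR privacy, the coalition's queries are then distributed as queries for the index $0^n$. Its view can thus be sampled exactly from its inputs and $f(x)$.

Theorem 2 with $\varepsilon=1/2$ and Lemma 5(1) prove part 1. Theorems 1 and 2 with Lemma 5(2) prove part 3.

### C. Active Security

We use cut-and-choose to detect wrong answers. The parties give their inputs to the trusted party of Lemma 5(3). They maintain a public set $\mathcal A$ of servers, initially $[K]$.

An iteration uses the scheme of Theorem 2 with server set $\mathcal A$ and $\varepsilon=1/2$. It consists of $J=8(\lambda+\lceil\log K\rceil+3)$ runs.

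1. The trusted party tosses coins $b_1,\dots,b_J$. In run $j$ it sends queries for $x$ if $b_j=1$, and for $0^n$ if $b_j=0$.
2. The servers submit their answers for all runs. Missing or malformed answers are replaced by zeros.
3. The trusted party publishes the coins, together with all queries and answers of the runs with $b_j=0$.
4. Each party checks the published answers against $f$. If some are wrong, their senders are removed from $\mathcal A$ and a new iteration starts. Otherwise the trusted party announces the majority of the decoded values of the runs with $b_j=1$.

Honest parties are never removed. So fewer than half of the members of $\mathcal A$ are corrupted, and there are at most $K$ iterations.

*Correctness.* Let $E$ be the set of runs in an iteration that contain a wrong answer. It is determined by the corrupted servers' queries and answers. By PIR privacy, it is independent of the coins.

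If $|E|\ge J/8$, the probability that no run in $E$ is published is at most $2^{-J/8}$. If $|E|<J/8$, the majority is correct whenever at least $J/4$ coins equal $1$. By Hoeffding's inequality, this fails with probability at most $e^{-J/8}$. Over all iterations, the error probability is at most $2K\cdot2^{-J/8}\le2^{-\lambda-2}$.

*Simulation.* The simulator records the corrupted parties' inputs and obtains $f(x)$. It runs the protocol with $0^n$ in place of $x$, and announces $f(x)$ at the end.

Published runs use $0^n$ in both executions. Unpublished runs are visible only through the corrupted servers' queries. Hence the two views have the same distribution before the announcement, and the executions differ only when the real output is wrong.

The trusted party samples elements of $\mathbb F_q$ by reducing sufficiently long random integers modulo $q$. This and the emulation can each be given error at most $2^{-\lambda-2}$. All circuits have total size $\mathrm{poly}(K,\lambda)\cdot2^{O(\log^3n)}$, which proves part 2. ∎

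## VIII. Conclusions

Superposition keys allow servers to be added to a PIR scheme one at a time while privacy holds against all but one of them. Each addition costs a quasi-polynomial factor. Committees of logarithmic size then give quasi-polynomial PIR against any constant fraction of colluding servers. It follows that unconditionally secure computation with an honest majority never requires exponential communication.

The results are asymptotic, and the constants are large. We do not obtain polynomial communication, which remains open even for two-server PIR [11]. We also leave open whether privacy against $K-1$ servers is possible with $N^{o(1)}$ bits when $K$ is of order $\log N$.

## Appendix

### A. Proof of Lemma 1

By the Chinese remainder theorem, there is a polynomial $\varphi$ of degree at most $2d+1$ with

$$\varphi\equiv0\pmod{y^{d+1}},\qquad\varphi\equiv1\pmod{(y-1)^{d+1}}.$$

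Let $h(y)=y^2-y$. Repeated division by $h$ gives $\varphi=\sum_{l=0}^d\varphi_lh^l$ with $\deg\varphi_l\le1$. Define

$$\Phi(y_1,\dots,y_j)=\sum_{l_1+\dots+l_j\le d}\ \prod_{i=1}^j\varphi_{l_i}(y_i)\,h(y_i)^{l_i}.$$

This polynomial has degree at most $j+2d$.

Every term of $\prod_i\varphi(y_i)-\Phi$ contains at least $d+1$ factors of the form $h(y_i)$, and each such factor vanishes at Boolean points. So for Boolean $\gamma$, the polynomials $\Phi(\gamma+B)$ and $\prod_i\varphi(\gamma_i+B_i)$ agree up to degree $d$ in $B$. Since $\varphi(\gamma_i+B_i)\equiv\gamma_i\pmod{B_i^{d+1}}$, the lemma follows. ∎

### B. Proof of Lemma 2

Fix $s$. Put $M=D+1$ and $b=\lfloor s/2\rfloor$. Let $\Delta$ be the number of subsets of $[b]$ of size at most $d$.

Since $s\ge s_0$, we have $M\le2^{b/4}$. Since $d\le b/32$ and the binary entropy of $1/32$ is less than $1/4$, we have $\Delta\le2^{b/4}$.

*Step 1: Choice of weights.* For $\omega\in\{0,\dots,M-1\}^b$ and $0\le r\le D$, let

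$$\mathcal F_r=\{X\in\{0,1\}^b:\omega\cdot X\equiv r\pmod M\}.$$

We choose $\omega$ so that no nonzero real function of degree at most $d$ vanishes on any $\mathcal F_r$.

Let $\zeta=e^{2\pi\mathrm i/M}$ and $\chi_I(X)=(-1)^{\sum_{a\in I}X_a}$. For $1\le j<M$ and $|I|,|I'|\le d$, put

$$\eta_j(I,I')=\mathbb E_X\big[\chi_I(X)\chi_{I'}(X)\zeta^{j\omega\cdot X}\big]=\prod_{a=1}^b\frac{1\pm\zeta^{j\omega_a}}2 ,$$

where $X$ is uniform and the signs depend only on $I$ and $I'$. For uniform $\omega$, the squared modulus of each factor has mean $1/2$, and the factors are independent. We can therefore fix $\omega$ with

$$\sum_{j,I,I'}|\eta_j(I,I')|^2\le(M-1)\Delta^22^{-b}.$$

Let $g=\sum_{|I|\le d}g_I\chi_I$ with $\sum_Ig_I^2=1$. Expanding the indicator of $\mathcal F_r$ in powers of $\zeta$ and applying the Cauchy–Schwarz inequality gives

$$M\,\mathbb E_X\big[g^2\mathbf 1_{\mathcal F_r}\big]=1+\sum_{j,I,I'}\zeta^{-jr}g_Ig_{I'}\eta_j(I,I')\ge1-(M-1)\Delta2^{-b/2}>0 .$$

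Thus restriction to $\mathcal F_r$ is injective on functions of degree at most $d$. Consequently there are real weights $\beta_r$ on $\mathcal F_r$ such that

$$\sum_{X\in\mathcal F_r}\beta_r(X)g(X)=g(0)\qquad\text{whenever }\deg g\le d. \tag{6}$$

*Step 2: Level sets.* Write $u=(X,X')$ with $X,X'\in\{0,1\}^b$. If $s$ is odd, the remaining coordinate has coefficient $0$ in $z$, and all weights below are supported where it equals $0$. Define

$$z(u)=\omega\cdot X-M|X'| .$$

For $X\in\mathcal F_r$, the number $\kappa=(\omega\cdot X-r)/M$ is an integer between $0$ and $b$. Spread the weight $\beta_r(X)$ evenly over the points $(X,X')$ with $|X'|=\kappa$. Call the resulting weights $\nu_r$. They are supported on $\{z=r\}$.

Let $Q$ have degree at most $d$. Averaging over $|X'|=\kappa$ replaces each monomial $X'_I$ by $\binom\kappa{|I|}/\binom b{|I|}$. It therefore turns $Q$ into a polynomial $\bar Q(X,\kappa)$ of total degree at most $d$. By (6),

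$$\sum_u\nu_r(u)Q(u)=\sum_{X\in\mathcal F_r}\beta_r(X)\,\bar Q\Big(X,\frac{\omega\cdot X-r}M\Big)=\bar Q\Big(0,-\frac rM\Big).$$

This is a polynomial in $r$ of degree at most $d$. It equals $1$ when $Q=1$.

*Step 3: A finite difference.* Put

$$\nu=\frac1{D!}\sum_{r=0}^D(-1)^{D-r}\binom Dr\nu_r .$$

The $D$-th finite difference annihilates polynomials of degree less than $D$, and it maps $r^D$ to $D!$. Hence

$$\sum_u\nu(u)z(u)^D=1,\qquad\sum_u\nu(u)\,u_I\,z(u)^e=0\quad\text{for } |I|\le d,\ 0\le e\le D-d-1. \tag{7}$$

*Step 4: Reduction modulo a prime.* The system (7) has at most $2^n$ unknowns. Its coefficients are integers of absolute value at most $(nM)^D$. It has a real solution, so by Cramer's rule it has a rational solution with a common denominator

$$1\le\delta_s\le\big(2^n(nM)^D\big)^{2^n}.$$

The product of the $\delta_s$ over all $s$ has $2^{O(n)}$ bits, and hence $2^{O(n)}$ prime factors. So some prime $q\le2^{O(n)}$ divides none of them. Then (7) is solvable over $\mathbb F_q$ for every $s$.

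Take such a solution and set $\mu(u)=(-1)^{s-|u|}\nu(u)$. By Möbius inversion, the coefficient of $u_I$ in $\mu z^e$ is

$$(-1)^{s-|I|}\sum_u\nu(u)\,z(u)^e\prod_{a\notin I}(1-u_a).$$

For $I=[s]$ and $e=D$, this equals $1$ by (7). For $|I|\ge s-d$, the product has degree at most $d$, so by (7) the coefficient vanishes for all $e\le D-d-1$. ∎

## References

[1] M. Ben-Or, S. Goldwasser, and A. Wigderson, "Completeness theorems for non-cryptographic fault-tolerant distributed computation," STOC, 1988.

[2] D. Chaum, C. Crépeau, and I. Damgård, "Multiparty unconditionally secure protocols," STOC, 1988.

[3] T. Rabin and M. Ben-Or, "Verifiable secret sharing and multiparty protocols with honest majority," STOC, 1989.

[4] D. Beaver, J. Feigenbaum, J. Kilian, and P. Rogaway, "Security with low communication overhead," CRYPTO, 1990.

[5] Y. Ishai and E. Kushilevitz, "On the hardness of information-theoretic multiparty computation," EUROCRYPT, 2004.

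[6] B. Chor, O. Goldreich, E. Kushilevitz, and M. Sudan, "Private information retrieval," *J. ACM*, 1998.

[7] D. Woodruff and S. Yekhanin, "A geometric approach to information-theoretic private information retrieval," *SIAM J. Comput.*, 2007.

[8] Z. Dvir and S. Gopi, "2-server PIR with subpolynomial communication," *J. ACM*, 2016.

[9] O. Barkol, Y. Ishai, and E. Weinreb, "On locally decodable codes, self-correctable codes, and $t$-private PIR," *Algorithmica*, 2010.

[10] A. Beimel, Y. Ishai, R. Kumaresan, and E. Kushilevitz, "On the cryptographic complexity of the worst functions," TCC, 2014.

[11] M. Ball, V. Podolskii, and M. Prior, "Quasipolynomial-size private simultaneous messages, improved PIR and LDC," arXiv:2612.15483, 2026.

[12] Q. Yan and D. Tuninetti, "Key superposition simultaneously achieves security and privacy in cache-aided linear function retrieval," arXiv:2009.06000, 2020.

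[13] R. Canetti, "Security and composition of multiparty cryptographic protocols," *J. Cryptology*, 2000.

[14] A. A. Sherstov, "Optimal bounds for sign-representing the intersection of two halfspaces by polynomials," *Combinatorica*, 2013.

[15] G. Bracha, "An $O(\log n)$ expected rounds randomized Byzantine generals protocol," *J. ACM*, 1987.

[16] O. Goldreich, *Foundations of Cryptography, Volume 2*, Cambridge University Press, 2004, Chapter 7.

[17] R. Cramer, I. Damgård, and J. B. Nielsen, *Secure Multiparty Computation and Secret Sharing*, Cambridge University Press, 2015.
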